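\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\title[Dilated cosines and the primitive circle problem]{M\"obius sums of dilated cosines\\ and the primitive circle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The remainder in the asymptotic formula for the number of coprime pairs of integers in a disc of radius $R$ is shown to be
\[
\Omega_\pm\Big(R^{1/2}\exp\Big(\frac{c\sqrt{\log R}}{\log\log R}\Big)\Big)
\]
for every $c<1$. In particular, it admits no bound of the form $R^{1/2}(\log R)^A$, either from above or from below. The result is unconditional. The proof extracts from the remainder a periodic sum of dilated cosines whose Mellin transform contains a large Euler product. The same estimate, with $c=1/6$, is obtained for the primitive points of an arbitrary plane lattice, where the known lower bound was $\Omega(R^{1/2})$ and the analogue of Hardy's $\Omega$-theorem was open. Corresponding results follow for the square-free divisor problem and for primitive Pythagorean triangles.
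\end{abstract}

\maketitle

\section{Introduction}\label{sect1}

The subject of this paper is the size of the remainder
\[
E(R):=\#\{(m,n)\in\Z^2:\ \gcd(m,n)=1,\ m^2+n^2\le R^2\}-\frac6\pi R^2
\]
in the primitive circle problem. If $P(R)$ denotes the number of nonzero points of $\Z^2$ in the same disc minus $\pi R^2$, then
\begin{equation}\label{mob}
E(R)=\sum_{k=1}^\infty\mu(k)P(R/k).
\end{equation}
Both remainders are conjectured to be $O(R^{1/2+\ve})$, and $P(R)$ is expected to stay within a small power of $\log R$ of $R^{1/2}$. We will prove that $E(R)$ does not stay within any such power.

The study of large values of $P$ goes back to Hardy, who showed that\footnote{We write $f=\Omega_+(g)$ if $\limsup f/g>0$, $f=\Omega_-(g)$ if $\liminf f/g<0$, and $f=\Omega_\pm(g)$ if both hold.}
\begin{equation}\label{hardy}
P(R)=\Omega_-\big(R^{1/2}(\log R)^{1/4}\big);
\end{equation}
see the survey \cite{IKKN}. The later improvements, by Hafner, Soundararajan \cite{S}, and most recently Lamzouri \cite{La}, concern powers of iterated logarithms, and Lamzouri's estimate is conjectured to be sharp. Much less is known about $E$. Upper bounds depend on the zeros of the zeta function. Following work of Huxley and Nowak \cite{HN} and others, Wu \cite{W} obtained $E(R)\ll R^{221/304+\ve}$ on the Riemann hypothesis. In the other direction, Nowak \cite{N} used a zero of $\zeta(s)$ on the critical line to prove that $|E(R)|\gg R^{1/2}$ on average. He treated all ellipses centered at the origin, and he remarked that there is ``little hope'' of a direct analogue of \eqref{hardy} for primitive points. One obstacle is that the proofs of \eqref{hardy} and its refinements need positive coefficients, and these are destroyed by the signs in \eqref{mob}.

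Our main result gives considerably more than such an analogue. Throughout the paper we write
\[
L(R):=\exp\Big(\frac{\sqrt{\log R}}{\log\log R}\Big).
\]

\begin{theorem}\label{circle}
For every $c<1$, we have
\[
E(R)=\Omega_\pm\big(R^{1/2}L(R)^c\big).
\]
Moreover, $\sup_{X\le R\le 2X}|E(R)|\ge X^{1/2}L(X)^c$ for all sufficiently large $X$.
\end{theorem}

Theorem~\ref{circle} will be deduced from a general theorem on trigonometric polynomials. Let $Q$ be the product of the primes up to $y$. When $R^{-1/2}E(R)$ is averaged over the radii $R\equiv u \pmod Q$, what survives is essentially a sum of the form
\[
\sum_{k\mid Q}\frac{\mu(k)}{\sqrt k}\cos\Big(\frac{2\pi u}k+\alpha\Big).
\]
Its Mellin transform in $u$ contains the factor $\prod_{p\le y}(1-p^{s-1/2})$. This product is very small at $s=0$. At the nearby point $s=\pi i/\log y$, however, we have $p^s\approx-1$ for most $p\le y$, and the product is very large. The second fact produces large values, and the first forces them to occur with both signs.

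Several of these ingredients have a history. Averaging a remainder over progressions with a highly composite difference is the method of Erd\H{o}s and Shapiro \cite{ES} and Montgomery \cite{Mo} for the mean value of Euler's function. It was extended to primitive points in rational polygons in \cite{BMNR}, where it gains a factor $\sqrt{\log\log R}$. The detection of oscillations of a sieve through complex values of a transform is familiar from the work of Maier \cite{Ma} and of Granville and Soundararajan \cite{GS}. Finally, Chamizo and Pastor \cite{CP} found a one-sided estimate of the same shape as ours for the number of all lattice points in a parabolic region, by means of an exact formula involving class numbers.

We will see that the general theorem is optimal, including the constant in the exponent, and that the restriction $c<1$ comes from the size of $Q$ that we are able to handle. The true maximal order of $E(R)$ is not determined here.

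Further results are stated in Section~\ref{sect2}. Section~\ref{sect3} contains the statement of the general theorem and the deduction of Theorem~\ref{circle}, and the general theorem is proved in Section~\ref{sect4}.

\section{Applications to ellipses and to arithmetic functions}\label{sect2}

Let $\Lambda$ be a lattice in $\R^2$ of covolume $|\Lambda|$. A vector of $\Lambda$ is primitive if it does not belong to $k\Lambda$ for any integer $k\ge2$, and we set
\[
E_\Lambda(R):=\#\{v\in\Lambda:\ v\text{ primitive},\ |v|\le R\}-\frac{6R^2}{\pi|\Lambda|}.
\]
This is the remainder for coprime pairs in an ellipse given by an arbitrary real positive definite form. It is also the remainder in the count of families of oriented primitive closed geodesics on the torus $\R^2/\Lambda$. To our knowledge, the best lower bound so far is Nowak's estimate $E_\Lambda(R)=\Omega(R^{1/2})$ from \cite{N}. For conditional upper bounds, see \cite{HN,Z}.

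\begin{theorem}\label{lattice}
For every lattice $\Lambda$ in $\R^2$, we have
\[
E_\Lambda(R)=\Omega_\pm\big(R^{1/2}L(R)^{1/6}\big).
\]
\end{theorem}

No Diophantine condition is imposed on $\Lambda$. The lengths of the dual vectors may therefore be extremely close to fractions with denominator $Q$, and such lengths survive the averaging. In Section~\ref{sect5} we show that, at a suitably chosen scale, there are too few of them to cancel the main contribution. The exponent $1/6$ has not been optimized.

We next consider two classical arithmetic remainders. Let $\omega(n)$ be the number of distinct prime factors of $n$, so that $2^{\omega(n)}$ counts the square-free divisors of $n$. Let $T(x)$ be the number of primitive Pythagorean triangles with hypotenuse at most $x$. We define
\begin{align*}
\Delta_1(x)&:=\sum_{n\le x}2^{\omega(n)}-\frac{x}{\zeta(2)}\Big(\log x+2\gamma-1-\frac{2\zeta'(2)}{\zeta(2)}\Big),\\
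\Delta_2(x)&:=T(x)-\frac{x}{2\pi}.
\end{align*}
The main terms are due to Mertens and to Lehmer \cite{Le}, respectively. Oscillations of $\Delta_1$ of size $x^{1/4}$ can be derived from the zeros of the zeta function; see \cite{MM}. The strongest earlier estimate that we know of, due to Kaczorowski and Wiertelak \cite{KW}, improves on this only by iterated logarithms.

\begin{theorem}\label{arith}
For every $c<1/\sqrt2$ and $j=1,2$, we have
\[
\Delta_j(x)=\Omega_\pm\big(x^{1/4}L(x)^c\big).
\]
\end{theorem}

The short proof is given in Section~\ref{sect6}.

\section{Proof of Theorem~\ref{circle} via sums of dilated cosines}\label{sect3}

We write $e(x):=e^{2\pi ix}$ and $x_+:=\max(x,0)$. The letter $p$ denotes a prime. Elements of multisets are always counted with multiplicity. For a large number $y$, we put
\[
Q:=\prod_{p\le y}p,\qquad S:=\sum_{p\le y}p^{-1/2}.
\]
By the prime number theorem, $\log Q\sim y$ and $S\sim2\sqrt y/\log y$. The general theorem reads as follows.

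\begin{theorem}\label{general}
Fix a real number $\alpha$ with $\cos\alpha\ne0$. Let $\cR$ be a finite multiset of numbers in $Q^{-1}\Z\cap[1,\infty)$ such that
\begin{equation}\label{sparse}
1\in\cR,\qquad\sum_{\lambda\in\cR}\lambda^{-7/5}\le y^2,
\end{equation}
and set
\[
F(u):=\sum_{\lambda\in\cR}\ \sum_{k\mid Q\lambda}\frac{\mu(k)}{k^{1/2}\lambda^{3/2}}\Big(1-\frac\lambda k\Big)_+\cos\Big(\frac{2\pi\lambda u}k+\alpha\Big).
\]
Then both $\max F$ and $-\min F$ are at least $\exp((1-o(1))S)$ as $y\to\infty$, uniformly in $\cR$.
\end{theorem}

To apply it to our three problems at once, we work with two multisets $\cL\subset(0,\infty)$ and $\cF\subset[1,\infty)$ that have the following properties.

\begin{enumerate}
\item[(A)] Each of them has $O(r^2\log(2+r))$ elements in $(0,r]$, and $1\in\cF$.
\item[(B)] Let $N(r):=\#\{\ell\in\cL:\ell\le r\}$. For some real function $M(r)=r^2(a_0+a_1\log r)$, the difference $P:=N-M$ satisfies $P(r)\ll r^{3/2}$ for $r>0$. The series $\mathcal Z(s):=\sum_{\ell\in\cL}\ell^{-s}$ continues holomorphically to $\mathbb C\setminus\{2\}$.
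\item[(C)] In the sense of distributions on $(0,\infty)$,
\begin{equation}\label{voronoi}
P(r)=a_2+r^{1/2}\sum_{\lambda\in\cF}\lambda^{-3/2}\re\big(A(\lambda r)e(\lambda r)\big).
\end{equation}
Here $a_2$ is a constant, $A$ is smooth, and there is a constant $A_0$ with $\re A_0\neq0$ such that $(A-A_0)^{(j)}(x)\ll_jx^{-1-j}$ for $x\ge1$ and $j\ge0$.
\end{enumerate}
In this setting, $E$ is defined by \eqref{mob}. By (B), that series converges absolutely and $E(r)\ll r^{3/2}$. Implied constants may depend on $\cL$, $\cF$, and the fixed parameters chosen below.

Let $\Lambda$ be a lattice, scaled so that the shortest nonzero vector of its dual has length $1$. Let $\cL$ and $\cF$ consist of the lengths of the nonzero vectors of $\Lambda$ and of its dual. Then (A) and (B) hold with $M(r)=\pi r^2/|\Lambda|$, since $\mathcal Z$ is an Epstein zeta function. Poisson summation, applied to $v\mapsto\int_{|v|}^\infty h$ for a test function $h$, gives
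\[
P(r)=-1+\frac1{|\Lambda|}\sum_{\lambda\in\cF}\frac r\lambda J_1(2\pi\lambda r).
\]
Thus \eqref{voronoi} holds with $A(x)=|\Lambda|^{-1}x^{1/2}e(-x)H_1^{(1)}(2\pi x)$. The asymptotic expansion of the Hankel function yields (C) with $A_0=e^{-3\pi i/4}/(\pi|\Lambda|)$. Finally, $E=E_\Lambda$ by M\"obius inversion.

We now describe the averaging. Fix a small $\ve>0$ and a smooth function $w\ge0$ with support in $[1,2]$ and integral $1$. Let $X$ be large, and suppose that
\begin{equation}\label{level}
Q\le X^{1/4-10\ve}.
\end{equation}
Put
\[
I(\theta):=\int_0^\infty\frac{E(r)}{r^{1/2}}\,e(-\theta r)\,w\Big(\frac rX\Big)\frac{dr}X,\qquad
g(u):=\sum_{|a|<Q}\Big(1-\frac{|a|}Q\Big)I\Big(\frac aQ\Big)e\Big(\frac{au}Q\Big).
\]
Since the Fej\'er kernel is nonnegative, $g(u)$ is the integral of $r^{-1/2}E(r)$ against a positive measure on $[X,2X]$. Integration by parts shows that the mass of this measure is $1+O(Q^2/X^2)$. Hence, for either choice of sign,
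\begin{equation}\label{average}
\pm g(u)\le2\sup_{X\le r\le2X}\big(\pm r^{-1/2}E(r)\big)_+.
\end{equation}

For $\lambda\in\cF$, let $b(\lambda)$ be an integer nearest to $Q\lambda$, and put $\delta(\lambda):=|\lambda-b(\lambda)/Q|$. Set $K:=X^{3/4}$. We call a pair $(\lambda,k)$ \emph{resonant} if
\[
k\mid b(\lambda),\qquad b(\lambda)/Q<k\le K,\qquad\delta(\lambda)\le kX^{\ve-1}.
\]

\begin{lemma}\label{projection}
Let $\cS$ be a submultiset of $\cF$ whose elements satisfy $\lambda\le X^{1/2}$ and $\delta(\lambda)\le1/X$. Define $F$ as in Theorem~\ref{general}, with $\cR=\{b(\lambda)/Q:\lambda\in\cS\}$ and $\alpha=\arg A_0$. Then, uniformly in $u$,
\[
g(u)=I(0)+|A_0|F(u)+O(X^{-\ve}+\Sigma_1+\Sigma_2),
\]
where
\[
\Sigma_1:=X^{1+\ve}\sum_{\lambda\in\cS}\frac{\delta(\lambda)}{\lambda^{3/2}},\qquad
\Sigma_2:=\sum_{\substack{(\lambda,k)\ \mathrm{resonant}\\ \lambda\in\cF\setminus\cS}}\frac1{k^{1/2}\lambda^{3/2}}.
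\]
\end{lemma}

\begin{proof}
Since $I(-\theta)=\overline{I(\theta)}$, it suffices to evaluate $I(\theta)$ for $\theta=a/Q$ with $0<a<Q$. We insert \eqref{mob} and begin with the terms $k>K$. Let
\[
h(r):=\int_r^\infty v^{-1/2}e(-\theta v)\,w\Big(\frac vX\Big)\frac{dv}X.
\]
This function vanishes for $r\ge2X$, and one integration by parts gives $h(r)\ll X^{-3/2}/\theta$ for all $r$. The $k$-th term of $I(\theta)$ equals $\mu(k)\int_0^{2X/k}h(kv)\,dP(v)$. The variation of $P$ on $(0,v]$ is $O(v^2(1+|\log v|))$, so the terms with $k>K$ contribute
\[
\ll\frac{X^{1/2}\log X}{\theta K}=\frac{Q\log X}{aX^{1/4}}.
\]
By \eqref{level}, the sum of this over $a$ is $O(X^{-\ve})$.

For $k\le K$ we use \eqref{voronoi}. The constant $a_2$ contributes $O(X^{-10})$, because $\theta X\ge X^{3/4}$. The pair $(\lambda,k)$ contributes $\frac12\mu(k)k^{-1/2}\lambda^{-3/2}(J^++J^-)$, where
\[
J^+:=\int_1^2w(x)A\Big(\frac{\lambda Xx}k\Big)e\Big(\Big(\frac\lambda k-\theta\Big)Xx\Big)dx
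\]
and $J^-$ is the same integral with $\overline A$ in place of $A$ and with frequency $-\lambda/k-\theta$. As $\lambda X/k\ge\lambda X^{1/4}$, property (C) shows that each derivative of the amplitude is bounded. Therefore
\[
J^\pm\ll_j\big(1+X|\lambda/k\mp\theta|\big)^{-j}\qquad(j\ge0).
\]
Consider the integrals $J^-$, and the integrals $J^+$ with $|\lambda/k-\theta|>X^{\ve-1}$. Each of them is $O(X^{-j\ve})$, and also $O((\lambda X^{1/4})^{-j})$ when $\lambda>2K$. By (A), their total contribution is $O(X^{-10})$ if $j$ is large enough.

In the remaining terms, $|\lambda-ka/Q|\le kX^{\ve-1}<1/(2Q)$, and so $ka=b(\lambda)$. As $a$ varies, these terms thus correspond exactly to the resonant pairs. Those with $\lambda\notin\cS$ contribute $O(\Sigma_2)$ to $g$.

If $\lambda\in\cS$, then $b(\lambda)\le2Q\lambda\le K$, so every divisor $k>b(\lambda)/Q$ of $b(\lambda)$ gives a resonant pair. For such a pair,
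\[
J^+=A_0+O\Big(\frac k{\lambda X}+\frac{X\delta(\lambda)}k\Big)=A_0+O\Big(\frac QX+X\delta(\lambda)\Big).
\]
We may also replace $\lambda^{-3/2}$ by $(b(\lambda)/Q)^{-3/2}$, with a relative error $O(\delta(\lambda))$. The main terms, together with their conjugates from negative $a$, then add up to $|A_0|F(u)$. Since $b(\lambda)$ has $O(X^\ve)$ divisors and $\sum_{\lambda\in\cS}\lambda^{-3/2}\ll X^{1/4}\log X$, the errors add up to $O(X^{-\ve}+\Sigma_1)$.
\end{proof}

We record a bound for $\Sigma_2$ that will be used twice. Split the sum into $O(\log^2X)$ dyadic blocks $Y\le\lambda<2Y$, $Z\le k<2Z$, where necessarily $Y\ll Z\le K$. Let $n(Y,Z)$ be the largest number of elements of $\cF\cap[Y,2Y)$ within distance $2ZX^{\ve-1}$ of a single point. In a block, $b(\lambda)$ takes $O(QY)$ values, and each has $O(X^\ve)$ divisors. Hence the block contributes
\begin{equation}\label{block}
\ll X^\ve Q\,(YZ)^{-1/2}\,n(Y,Z).
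\end{equation}

Lemma~\ref{projection} says nothing about the mean value $I(0)$, which depends on the zeros of $\zeta(s)$. The next lemma shows that we do not need to know it.

\begin{lemma}\label{landau}
Let $0<c<c'$. Suppose that there are arbitrarily large $X$, each with a corresponding $Q$, such that
\begin{equation}\label{osc}
\max g\ge I(0)+L(X)^{c'}\qquad\text{and}\qquad\min g\le I(0)-L(X)^{c'}.
\end{equation}
Then $E(r)=\Omega_\pm(r^{1/2}L(r)^c)$.
\end{lemma}

\begin{proof}
The function $\mathcal E(s):=\int_1^\infty E(r)r^{-s-1}dr$ is holomorphic for $\re s>3/2$. For $\re s>2$, it is the sum of $\mathcal Z(s)/(s\zeta(s))$, an entire function, and a rational function whose only pole is at $2$. Since $\zeta$ has no positive real zeros, $\mathcal E$ continues holomorphically to a neighborhood of $[1/2,\infty)$.

Assume that, for one choice of sign, $\pm E(r)\le r^{1/2}L(r)^c$ for all $r\ge r_0$. We may take $r_0$ so large that $\psi(v):=c\sqrt v/\log v$ is concave and satisfies $0<v\psi'(v)\le\psi(v)/2$ for $v\ge\log r_0$. For large $X$, put $V:=L(X)^c$ and $\nu:=\psi'(\log X)$. Then $X^\nu\le V^{1/2}$, and
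\[
B(r):=V(r/X)^\nu r^{1/2}\mp E(r)\ge0\qquad(r\ge1).
\]
Indeed, this follows from concavity when $r\ge r_0$, and from $VX^{-\nu}\ge V^{1/2}$ when $r<r_0$.

Landau's theorem \cite[Lemma 15.1]{MV} states that the Mellin integral over $[1,\infty)$ of a nonnegative function is singular at its abscissa of convergence. Consequently
\[
\int_1^\infty B(r)r^{-s-1}dr=\frac{VX^{-\nu}}{s-\frac12-\nu}\mp\mathcal E(s)
\]
for all real $s>\frac12+\nu$. We take $s=\frac12+\nu+1/\log X$ and keep only the range $[X,2X]$, where $r^{-s-1}\gg r^{-1/2}X^{-1-\nu}$. This gives
\[
\mp I(0)\le\int_X^{2X}\frac{B(r)}{r^{1/2}}\,w\Big(\frac rX\Big)\frac{dr}X\ll V\log X+X^\nu\ll V\log X.
\]
Together with \eqref{average}, it follows that $\pm(g(u)-I(0))\le CL(X)^c\log X$ for all $u$ and some constant $C$. This contradicts \eqref{osc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{circle}]
We assume Theorem~\ref{general}, which is proved in the next section. Apart from (A)--(C), we will use only the following property of the lattice $\Z^2$.
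\begin{enumerate}
\item[(D)] Every element of $\cF$ is of the form $\sqrt n$ with $n$ a positive integer, and its multiplicity is $O_\eta(n^\eta)$ for every $\eta>0$.
\end{enumerate}
Given a large $X$, take $y=(\frac14-11\ve)\log X$, so that \eqref{level} holds. Let $\cS$ consist of the integers in $\cF$ that do not exceed $X^{1/2}$. Then $\Sigma_1=0$ and $\cR=\cS$. By (D), the sum in \eqref{sparse} is bounded.

We claim that every pair occurring in $\Sigma_2$ satisfies
\begin{equation}\label{large}
\lambda k\gg X^{1-\ve}Q^{-2}.
\end{equation}
This is clear if $\lambda>X^{1/2}$, since $k\gg\lambda$. Otherwise $\lambda=\sqrt n$ is irrational, and then
\[
Q^{-2}\le\big|n-b(\lambda)^2/Q^2\big|\le3\lambda\delta(\lambda)\le3\lambda kX^{\ve-1}.
\]
By (D), we have $n(Y,Z)\ll X^\ve(1+YZX^{\ve-1})$. Using \eqref{block}, \eqref{large}, and $YZ\ll K^2$, we find that each block contributes
\[
\ll X^{2\ve}Q\big((YZ)^{-1/2}+(YZ)^{1/2}X^{\ve-1}\big)\ll X^{3\ve}\big(Q^2X^{-1/2}+QX^{-1/4}\big)\ll X^{-7\ve}.
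\]
Thus $\Sigma_2=o(1)$, and Lemma~\ref{projection} gives $g=I(0)+|A_0|F+o(1)$.

We have $S\sim\sqrt{1-44\ve}\,\log L(X)$. Hence, given $c'<1$, we can choose $\ve$ so that Theorem~\ref{general} yields \eqref{osc} for all large $X$. The first assertion now follows from Lemma~\ref{landau}. The second follows from \eqref{average}, because \eqref{osc} implies $\max|g|\ge L(X)^{c'}$.
\end{proof}

The example $\cR=\{1\}$ shows that Theorem~\ref{general} cannot be improved. In that case
\[
|F(u)|\le\sum_{k\mid Q}k^{-1/2}=\prod_{p\le y}\big(1+p^{-1/2}\big)\le e^S.
\]
On a logarithmic scale, the signs $\mu(k)$ therefore cause no loss at all. A modulus $Q=X^\vartheta$ corresponds to $e^S=L(X)^{2\sqrt\vartheta+o(1)}$, and the range $c<1$ reflects the exponent $1/4$ in \eqref{level}. If that exponent could be raised to $1$, we would obtain every $c<2$.

\section{Mellin transforms and the proof of Theorem~\ref{general}}\label{sect4}

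Fix $0<\rho<1$ and $0<\eta<1/4$. Each $\lambda\in\cR$ will be written in lowest terms as $\lambda=a/d$, so that $d\mid Q$. We first damp the terms for which $d$ has many prime factors.

Let $n$ be a random residue modulo $Q$ whose reductions modulo the primes $p\le y$ are independent. For each $p$, the reduction is set equal to $0$ with probability $\rho$ and is otherwise chosen uniformly. If $\theta\in Q^{-1}\Z$ has reduced denominator $q(\theta)$, then $\mathbb E\,e(\theta n)=\rho^{\omega(q(\theta))}$. Therefore
\[
G(u):=\mathbb E\,F(u+n)=\sum_{\lambda\in\cR}\sum_{k\mid Q\lambda}\beta(\lambda,k)\Big(1-\frac\lambda k\Big)_+\cos\Big(\frac{2\pi\lambda u}k+\alpha\Big),
\]
where $\beta(\lambda,k):=\mu(k)k^{-1/2}\lambda^{-3/2}\rho^{\omega(q(\lambda/k))}$. Since $\min F\le G\le\max F$, it is enough to find large values of $G$. We introduce the finite sums
\[
\Phi(s):=\sum_{\lambda,k}\beta(\lambda,k)(k/\lambda)^s,\qquad\Phi^+(s):=\sum_{\lambda,k}|\beta(\lambda,k)|(k/\lambda)^s,
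\]
taken over all $\lambda\in\cR$ and $k\mid Q\lambda$, and we put
\[
\Pi(s):=\prod_{p\le y}\big(1-\rho p^{s-1/2}\big),\qquad H:=\exp\big((\log y)^2\big).
\]

\begin{lemma}\label{factor}
Let $y$ be large. The function $D:=\Phi/\Pi$ is holomorphic and satisfies $|D(s)|\le H$ for $|\re s|\le1/20$. For real $s$ in this strip, we also have $D(s)\ge1$ and
\begin{equation}\label{absolute}
\Phi^+(s)\le H\prod_{p\le y}\big(1+p^{s-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
A square-free number $k$ divides $Q\lambda=aQ/d$ if and only if each of its prime factors divides $a$ or $Q/d$. Such a $k$ is coprime to $d$, and $q(\lambda/k)=dk/\gcd(k,a)$. Summing over $k$ and dividing by $\Pi(s)$, we get
\begin{equation}\label{D}
D(s)=\sum_{\lambda\in\cR}\lambda^{-3/2-s}\rho^{\omega(d)}\prod_{p\mid a}\big(1-p^{s-1/2}\big)\prod_{p\mid ad,\ p\le y}\big(1-\rho p^{s-1/2}\big)^{-1}.
\end{equation}
For real $s$ in the strip, all terms are positive and the term $\lambda=1$ equals $1$. Hence $D(s)\ge1$.

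Throughout the strip, $|p^{s-1/2}|\le p^{-9/20}<3/4$. The two products in \eqref{D} are therefore together at most
\[
\exp\Big(8\sum_{p\mid ad}p^{-9/20}\Big)\le\exp\big(C(\log ad)^{11/20}\big)
\]
in modulus, with $C$ absolute. Since $ad=\lambda d^2\le\lambda y^{2\omega(d)}$, Young's inequality gives
\begin{align*}
C(\log ad)^{11/20}&\le C(\log\lambda)^{11/20}+C\big(2\omega(d)\log y\big)^{11/20}\\
&\le\tfrac1{20}\log\lambda+\omega(d)\log(1/\rho)+O_\rho\big((\log y)^{11/9}\big).
\end{align*}
Each term of \eqref{D} is thus at most $\lambda^{-7/5}\exp(O_\rho((\log y)^{11/9}))$ in modulus, and \eqref{sparse} yields $|D(s)|\le H$. For real $s$, the same summation over $k$ gives
\[
\Phi^+(s)\le\prod_{p\le y}\big(1+p^{s-1/2}\big)\sum_{\lambda\in\cR}\lambda^{-3/2-s}\rho^{\omega(d)}\prod_{p\mid a}\big(1+p^{s-1/2}\big),
\]
and the estimate just made proves \eqref{absolute}.
\end{proof}

From now on, we set $\sigma:=1/y$ and $t_0:=\pi/\log y$.

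\begin{lemma}\label{point}
We have $|\Phi(\sigma)|\le H$. Moreover, there is a point $s_0=\sigma+it$ with $(1-\eta)t_0\le t\le t_0$ such that
\[
|\Phi(s_0)|\ge\exp\big((\rho\cos2\pi\eta-o(1))S\big).
\]
\end{lemma}

\begin{proof}
The first claim follows from $0<\Pi(\sigma)\le1$.

Consider the disc with center $\sigma$ and radius $2t_0$, slit along the segment $\mathcal I$ from $\sigma+i(1-\eta)t_0$ to $\sigma+it_0$. For large $y$, the disc lies in the strip of Lemma~\ref{factor}. By scale invariance, the harmonic measure $\kappa>0$ of $\mathcal I$ at the center depends only on $\eta$. Since $\log|D|$ is subharmonic,
\[
1\le|D(\sigma)|\le\big(\max_{\mathcal I}|D|\big)^\kappa H^{1-\kappa}.
\]
We may therefore choose $s_0=\sigma+it\in\mathcal I$ with $|D(s_0)|\ge H^{-1/\kappa}=e^{-o(S)}$.

Next, $p^\sigma=1+o(1)$ uniformly for $p\le y$, so that
\[
\log|\Pi(s_0)|=-\rho\sum_{p\le y}\frac{\cos(t\log p)}{p^{1/2}}+o(S).
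\]
The primes below $y^{1-\eta}$ contribute $O(y^{(1-\eta)/2})=o(S)$. For the other primes, we have $\pi-2\pi\eta\le t\log p\le\pi$, and hence $-\cos(t\log p)\ge\cos2\pi\eta$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Put $U:=Q^2$, and note that $U^\sigma\ll1$. Let $s$ be either $\sigma$ or $s_0$. For $\theta\ge1/Q$, the Mellin transforms of the sine and the cosine give
\[
\int_0^U\cos(2\pi\theta u+\alpha)u^{s-1}du=\frac{\Gamma(s)\cos(\alpha+\pi s/2)}{(2\pi\theta)^s}+O(1/Q),
\]
because the integral over $(U,\infty)$ is $O(U^{\sigma-1}/\theta)$. Every frequency $\theta=\lambda/k$ of $G$ is at least $1/Q$. We sum over these frequencies, using
\[
0\le1-(1-\theta)_+=\min(1,\theta)\le\theta^{\sigma+1/20}
\]
to remove the weights $(1-\theta)_+$. The result is
\[
\widetilde G(s):=\int_0^UG(u)u^{s-1}du=\frac{\Gamma(s)\cos(\alpha+\pi s/2)}{(2\pi)^s}\Big(\Phi(s)+O\big(\Phi^+(-\tfrac1{20})\big)\Big)+O\Big(\frac{\Phi^+(0)}Q\Big).
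\]
By \eqref{absolute}, we have $\Phi^+(-\frac1{20})\le\exp(O(y^{9/20}))=e^{o(S)}$ and $\Phi^+(0)\le He^S=o(Q)$. As $s\to0$ and $\cos\alpha\ne0$, the factor in front has modulus $\asymp1/|s|$, and $1\le1/|s|\le y$. Lemma~\ref{point} therefore gives
\begin{equation}\label{two}
|\widetilde G(\sigma)|\le e^{o(S)},\qquad|\widetilde G(s_0)|\ge\exp\big((\rho\cos2\pi\eta-o(1))S\big).
\end{equation}

Choose a sign and let $V:=\max(\pm G)$. Then $V\ge0$, since $G$ has mean zero. The function $V\mp G$ is nonnegative, and so
\[
|\widetilde G(s_0)|\le\int_0^U\big(V\mp G(u)\big)u^{\sigma-1}du+V\int_0^Uu^{\sigma-1}du\le|\widetilde G(\sigma)|+2yU^\sigma V.
\]
In view of \eqref{two}, this implies $V\ge\exp((\rho\cos2\pi\eta-o(1))S)$. The theorem follows, since $\rho$ may be taken arbitrarily close to $1$ and $\eta$ arbitrarily close to $0$.
\end{proof}

\section{Resonances of an arbitrary lattice}\label{sect5}

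We turn to Theorem~\ref{lattice}. Its statement is invariant under scaling, so we normalize $\Lambda$ as in Section~\ref{sect3}. A shortest nonzero dual vector can be completed to a basis. Hence $\cF$ consists of the numbers
\[
\lambda(m,n)=(m^2+q_2mn+q_3n^2)^{1/2},\qquad(m,n)\in\Z^2\setminus\{0\},
\]
for a positive definite form with real coefficient vector $\mathbf q=(1,q_2,q_3)$. In the absence of (D), we need a substitute for the separation between rational and irrational elements of $\cF$. The following lemma provides one at one of three scales.

\begin{lemma}\label{gap}
For $j\ge1$, let $\mathcal M_j$ be the set of nonzero pairs $(m,n)$ for which $\lambda=\lambda(m,n)$ satisfies $\lambda\le Q^4$ and $\delta(\lambda)\le Q^{-40j}$. If $Q$ is large, then there is a $j\in\{1,2,3\}$ with the following two properties.
\begin{enumerate}
\item[(i)] We have $\delta(\lambda(m,n))\ll Q^{-40j-16}$ on $\mathcal M_j$.
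\item[(ii)] There is a positive definite integral binary quadratic form with coefficients $O(Q^{80})$ whose values on $\mathcal M_j$ are perfect squares.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(m,n)\in\mathcal M_1$, write $\lambda=\lambda(m,n)$ and $b=b(\lambda)$, and consider the integer vector
\[
\mathbf v:=(Q^2m^2-b^2,\ Q^2mn,\ Q^2n^2).
\]
Since $\mathbf v\cdot\mathbf q=Q^2\lambda^2-b^2$, we have
\begin{equation}\label{vector}
|\mathbf v|\ll Q^{10},\qquad Q^2\delta(\lambda)\le|\mathbf v\cdot\mathbf q|\le3Q^6\delta(\lambda).
\end{equation}
Let $V_j\subset\R^3$ be the span of the vectors coming from $\mathcal M_j$. In the determinant of three vectors coming from $\mathcal M_1$, we may replace the first coordinates by the numbers $\mathbf v\cdot\mathbf q$. The determinant is thus an integer of size $O(Q^{-34}Q^{20})$, so it vanishes. Hence $\dim V_1\le2$. As $V_1\supset V_2\supset V_3\supset V_4$, there is a $j\le3$ with $V_j=V_{j+1}=:V$.

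Choose a basis of $V$ among the vectors coming from $\mathcal M_{j+1}$. Its Gram determinant is a positive integer of size $O(Q^{40})$, and so the vectors of the dual basis of $V$ have length $O(Q^{10})$. If $\pi_V$ is the orthogonal projection onto $V$, it follows from \eqref{vector} that
\begin{equation}\label{proj}
|\pi_V\mathbf q|\ll Q^{10}Q^{6-40(j+1)}=Q^{-40j-24}.
\end{equation}
(This is trivial if $V=\{0\}$.) For $\mathbf v$ coming from $\mathcal M_j$, we get $|\mathbf v\cdot\mathbf q|=|\mathbf v\cdot\pi_V\mathbf q|\ll Q^{-40j-14}$. By \eqref{vector}, this proves (i).

To prove (ii), fix $r_0>0$ such that every vector within $2r_0$ of $\mathbf q$ represents a positive definite form. Fix also a rational vector $\mathbf z$ with $|\mathbf z-\mathbf q|<r_0$. These choices do not depend on $Q$. By \eqref{proj}, the vector $\mathbf z-\pi_V\mathbf z$ lies within $2r_0$ of $\mathbf q$. Its entries are rational, with a common denominator $O(Q^{40})$. Clearing this denominator, we obtain an integer vector $(z_1,z_2,z_3)$ of size $O(Q^{40})$ which is orthogonal to $V$ and represents a positive definite form. On $\mathcal M_j$, the orthogonality gives
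\[
z_1(z_1m^2+z_2mn+z_3n^2)=(z_1b/Q)^2.
\]
The left-hand side is an integer, and hence a perfect square.
\end{proof}

We count the square values by Heath-Brown's square sieve \cite{HB}. The proof is included because we need uniformity in the coefficients.

\begin{lemma}\label{sieve}
Let $f$ be a positive definite integral binary quadratic form with coefficients $O(Q^{80})$, and let $(\log Q)^3\le Y\ll Q^4$. Then $f(x)$ is a square for only $O(Y^{4/3}\log Y)$ points $x\in\Z^2\cap[-Y,Y]^2$.
\end{lemma}

\begin{proof}
Put $W:=Y^{2/3}\ge(\log Q)^2$, and let $\cP$ be the set of primes in $(W,2W]$ that do not divide the discriminant of $f$. A nonzero integer of size $Q^{O(1)}$ has $O(\log Q)=o(W/\log W)$ prime factors. Therefore $\#\cP\asymp W/\log W$. For the same reason, if $f(x)$ is a nonzero square, then the Legendre symbols $\chi_p$ satisfy $\sum_{p\in\cP}\chi_p(f(x))\ge\#\cP/2$. Fix a Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on $[-1,1]^2$. The number of nonzero points to be counted is at most
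\begin{equation}\label{square}
\frac4{(\#\cP)^2}\sum_{p,p'\in\cP}\ \sum_{x\in\Z^2}\varphi(x/Y)\,\chi_p(f(x))\,\chi_{p'}(f(x)).
\end{equation}
The terms with $p=p'$ contribute $O(Y^2/\#\cP)=O(Y^{4/3}\log Y)$.

For the other terms, we first show that
\[
\Big|\sum_{x\in(\Z/p\Z)^2}\chi_p(f(x))\,e(h\cdot x/p)\Big|\le2p\qquad(p\in\cP,\ h\in\Z^2).
\]
The symbol is constant on each of the $p+1$ punctured lines through the origin. The exponentials sum to $p-1$ on a line orthogonal to $h$, and to $-1$ on every other line. This proves the bound when $h\not\equiv0\pmod p$. When $h\equiv0$, the sum vanishes. Indeed, the nonsingular conic $z^2=f(x)$ has exactly $p+1$ projective points, so the values of the symbol on the $p+1$ lines add up to zero.

By the Chinese remainder theorem, the corresponding complete sums modulo $d=pp'$ are at most $4d$ in modulus when $p\ne p'$. Since $d>Y$, Poisson summation bounds the inner sum in \eqref{square} by
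\[
4d\,(Y/d)^2\sum_{h\in\Z^2}|\widehat\varphi(Yh/d)|\ll d\ll Y^{4/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattice}]
Let $y$ be large and let $j$ be given by Lemma~\ref{gap}. We choose
\[
X:=Q^{40j+10},\qquad\ve:=1/1000,\qquad\cS:=\{\lambda(m,n):(m,n)\in\mathcal M_j\}.
\]
Then $Q^{50}\le X\le Q^{130}$, so that \eqref{level} holds and $X^\ve\le Q^{0.13}$. By Lemma~\ref{gap}(i), we have $\delta(\lambda)\ll Q^{-6}X^{-1}$ on $\cS$. Hence Lemma~\ref{projection} applies, and
\[
\Sigma_1\ll X^\ve Q^{-6}\sum_{\lambda\in\cF,\ \lambda\le Q^4}\lambda^{-3/2}\ll X^\ve Q^{-4}=o(1).
\]

If $(\lambda,k)$ is resonant and $\lambda\le Q^4$, then $k\le b(\lambda)\le2Q^5$. This gives $\delta(\lambda)\le2Q^5X^{\ve-1}\le Q^{-40j}$, and so $\lambda\in\cS$. Only blocks with $Y\gg Q^4$ therefore occur in $\Sigma_2$. By the classical estimate of van der Corput (see \cite[\S3.1]{IKKN}), the number of elements of $\cF$ up to $r$ is $\pi|\Lambda|r^2+O(r^{2/3})$. Thus $n(Y,Z)\ll Y^{2/3}+YZX^{\ve-1}$. As $Y\ll Z\le K$, it follows from \eqref{block} that each block contributes
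\[
\ll X^\ve Q\big(Y^{-1/3}+X^{\ve-1/4}\big)\ll Q^{-1/5}.
\]
Hence $\Sigma_2=o(1)$, and $g=I(0)+|A_0|F+o(1)$.

It remains to check \eqref{sparse}. Clearly $1\in\cR$. We estimate the elements of $\cS$ below $(\log Q)^3$ trivially, and the others by Lemma~\ref{gap}(ii) and Lemma~\ref{sieve}. Since $b(\lambda)/Q\asymp\lambda$, we obtain
\[
\sum_{\lambda\in\cR}\lambda^{-7/5}\ll(\log Q)^{9/5}+\sum_{i\ge1}i\,2^{(4/3-7/5)i}\ll y^{9/5}.
\]
Theorem~\ref{general} is therefore applicable for large $y$. Because $\log X\le(130+o(1))y$, we have
\[
S\ge\Big(\frac2{\sqrt{130}}-o(1)\Big)\log L(X).
\]
As $2/\sqrt{130}>0.17>1/6$, the inequalities \eqref{osc} hold with $c'=0.17$, and Lemma~\ref{landau} completes the proof.
\end{proof}

Lemma~\ref{gap} uses the fact that $\lambda(m,n)^2$ depends linearly on finitely many real parameters. Our argument does not decide whether Theorem~\ref{lattice} extends to all smooth convex domains with positive curvature.

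\section{Square-free divisors and Pythagorean triangles}\label{sect6}

\begin{proof}[Proof of Theorem~\ref{arith}]
Let $\tau(n)$ be the number of divisors of $n$. Let $\cL$ consist of the numbers $2\sqrt n$ and $\cF$ of the numbers $\sqrt n$, each with multiplicity $\tau(n)$. Write $x=r^2/4$ and take $M(r)=x(\log x+2\gamma-1)$. Then $P(r)$ is the remainder in Dirichlet's divisor problem at $x$, and $\mathcal Z(s)=2^{-s}\zeta(s/2)^2$. Properties (A), (B), and (D) are immediate.

Voronoi's formula \cite[Chapter 3]{I} states that, for $x\notin\Z$,
\[
P(r)=\frac14-\sum_{\lambda\in\cF}\frac r{2\lambda}\Big(Y_1(2\pi\lambda r)+\frac2\pi K_1(2\pi\lambda r)\Big),
\]
where $Y_1$ and $K_1$ are Bessel functions and the series converges boundedly on compact subsets of $(0,\infty)$. This is \eqref{voronoi} with
\[
A(v)=\frac12v^{1/2}e(-v)\Big(iH_1^{(1)}(2\pi v)-\frac2\pi K_1(2\pi v)\Big),
\]
and (C) holds with $A_0=e^{-\pi i/4}/(2\pi)$. The identity $2^{\omega(n)}=\sum_{k^2\mid n}\mu(k)\tau(n/k^2)$ shows that $E(r)=\Delta_1(x)$. The proof of Theorem~\ref{circle} used only (A)--(D), so it gives $E(r)=\Omega_\pm(r^{1/2}L(r)^c)$ for every $c<1$. Since $L(2\sqrt x)=L(x)^{1/\sqrt2+o(1)}$, the assertion about $\Delta_1$ follows.

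We now return to the lattice $\Z^2$. By Euclid's parametrization, the number of coprime pairs of opposite parity with $m^2+n^2\le x$ is $8T(x)+4$ for $x\ge1$. The map $(m,n)\mapsto(m+n,m-n)$ doubles $m^2+n^2$ and takes the coprime pairs of opposite parity bijectively onto the coprime pairs of odd integers. Therefore
\[
E(\sqrt x)=8\Delta_2(x)+8\Delta_2(x/2)+8\qquad(x\ge2).
\]
A one-sided bound $\pm\Delta_2(x)\le x^{1/4}L(x)^c$ for all large $x$, with $0<c<1/\sqrt2$, would thus contradict Theorem~\ref{circle}.
\end{proof}

\end{document}
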